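\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{An $n\log n$ Upper Bound for the Optimal Ball and Horoball Covering
Density of Hyperbolic $n$-space
\footnote{Mathematics Subject Classification 2020: 52C17, 51M10, 60D05. \newline
Keywords and phrases: covering, horoball, hyperbolic geometry, invariant
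measure, Rogers' bound.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study coverings of $n$-dimensional hyperbolic space by congruent balls and by
horoballs. We prove that Rogers' covering bound (1957) holds there up to an
absolute constant, uniformly in the radius: for all $n\ge2$ and $0<r\le\infty$
there is an isometry-invariant random covering by balls of radius $r$ whose
density, in the sense of Bowen and Radin, is at most $Cn\log n$. The classical
method gives $O(n\log n+nr)$, and no bound for horoballs. We also extend the
theorem of Erd\H{o}s and Rogers: for every radius there is a covering in which
no point is interior to more than $Cn\log n$ balls.
\end{abstract}

\section{Introduction}

Two basic problems of discrete geometry ask for the densest packing and for the
thinnest covering by congruent balls of the sphere $\mathbb{S}^n$, Euclidean
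space $\EE^n$, or hyperbolic space $\HH^n$. Exact solutions are rare. For
coverings of $\EE^n$, however, the optimal density $\vartheta(\EE^n)$ is known
up to a factor of order $\log n$. Coxeter, Few and Rogers \cite{CFR} showed that
$\vartheta(\EE^n)\ge(e^{-3/2}+o(1))n$, and Rogers \cite{Ro} proved the following
upper bound.

\begin{theorem}[C.~A.~Rogers]\label{thm:rogers}
For $n\ge3$ there is a periodic covering of $\EE^n$ by congruent balls with
density at most $n\log n+n\log\log n+5n$.
\end{theorem}

Erd\H{o}s and Rogers \cite{ER} found coverings in which, moreover, no point is
covered more than $O(n\log n)$ times. The leading constant in Theorem
\ref{thm:rogers} was halved by Dumer \cite{Du}, but the order has not been
improved; see \cite{LL} for a recent account. B\"or\"oczky Jr.\ and Wintsche
\cite{BW} obtained density and multiplicity $O(n\log n)$ on $\mathbb{S}^n$, for
caps of any radius.

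In $\HH^n$ the meaning of density requires care, as an example of B\"or\"oczky
\cite{B74} shows. We follow the approach of Bowen and Radin \cite{BR}, see also
\cite{Bo}. A ball of radius $r=\infty$ is understood to be a horoball. An
\emph{invariant covering} is a random locally finite family $\cB$ of closed balls
of radius $r$ that covers $\HH^n$ almost surely, and whose law is invariant under
all isometries. Its density and the optimal covering density are
\begin{equation}
\delta(\cB)=\bE\,\#\{B\in\cB : o\in B\},\qquad
\vartheta_n(r)=\inf_{\cB}\delta(\cB),
\end{equation}
where the choice of $o\in\HH^n$ is immaterial. If a covering has a discrete
symmetry group of finite covolume, such as the group of a Coxeter simplex tiling,
then a randomly placed copy of it is an invariant covering, and $\delta$ is the
usual volume ratio in a fundamental domain.

L.~Fejes T\'oth \cite{FT} expected the inspheres and circumspheres of the tiling
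$\{5,3,3,3\}$ to give the densest packing and the thinnest covering of $\HH^4$.
Kozma and Szirmai \cite{KS} exceeded his packing density with horoball packings
of density $0.71644896\dots$, so in $\HH^4$, as in $\HH^2$ and $\HH^3$, infinite
radius is a case of special interest. On the covering side there are explicit
constructions in low dimensions, among them the horoball covering of $\HH^3$ of
density $1.280\dots$; see Moln\'ar and Szirmai \cite{MS} and Eper and Szirmai
\cite{ES}. For packings in high dimensions, Cohn and Zhao \cite{CZ} carried the
Kabatiansky--Levenshtein bound over to $\HH^n$ uniformly in $r$, and lower bounds
are given in \cite{GKLP}. Coverings of bounded multiplicity by balls of a fixed
radius appear in \cite[Section 9]{HLS}.

The random method behind Theorem \ref{thm:rogers} works in $\HH^n$, but it gives
$O(n\log n+nr)$ (Proposition \ref{prop:small}). This is unbounded in $r$ even
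when the dimension is fixed. The reason is that independent random balls of
bounded density leave holes, and one extra ball for each hole adds a density of
order $e^{(n-1)r}$. We know of no earlier bound for general $n$ that is
independent of the radius.

In this paper we prove that
\[
\vartheta_n(r)\le Cn\log n\qquad\text{for all } n\ge2 \text{ and } 0<r\le\infty,
\]
with an absolute constant $C$, together with the corresponding bound on the
multiplicity (Theorem \ref{thm:main}). We first show that the holes left by a
Poisson family of balls can be enclosed in compact convex sets lying far apart.
We then cover all these sets at once by a second random family, each ball of
which takes part in covering many of them. For a single set we use Euclidean
coverings on horospherical layers. The resulting probability laws are combined by
multiplying their densities, and negative curvature makes the products
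consistent. This last device is adapted from the construction of locally
consistent distributions for expanding constraint systems in complexity theory
\cite{BGMT}.

\section{Preliminaries from Hyperbolic Geometry}

Throughout, $n\ge2$, the constants implied by $O(\cdot)$ are absolute, and
\begin{equation}\label{eq:constants}
d=n-1,\quad m=\lceil4\sqrt d\,\rceil,\quad \varepsilon=\frac1{10n},\quad
r_0=\log(10n),\quad D=50r_0 .
\end{equation}
Thus $4\sqrt d\le m\le5\sqrt d$. Let $\omega_k$ be the volume of the unit ball of
$\EE^k$. Since $\omega_n/\omega_d=\int_{-1}^1(1-t^2)^{d/2}dt\le\sqrt{2\pi/d}$ and
$n\le2d$, we have
\begin{equation}\label{eq:omega}
n\omega_n\le1.3\,m\,\omega_d .
\end{equation}

\subsection{The Half-space Model}

A \emph{chart} is an isometry from $\HH^n$, of curvature $-1$, onto the
half-space $\{(x,y):x\in\EE^d,\ y>0\}$ with the distance
\begin{equation}\label{eq:dist}
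\cosh\dist\big((x,y),(x',y')\big)=\frac{|x-x'|^2+y^2+y'^2}{2yy'} .
\end{equation}
We call $y$ the height. We write $N_t(F)$ for the closed $t$-neighborhood of a
set or point $F$, and $[p,p']$ for a geodesic segment. A ball of radius $t$ has
volume $V(t)=n\omega_n\int_0^t\sinh^du\,du$. As $(\sinh u)/(ue^u)$ is decreasing,
\begin{equation}\label{eq:ratio}
V(t)/V(t')\le(t/t')^ne^{n(t-t')}\qquad(0<t'\le t).
\end{equation}
A set is \emph{$\eta$-separated} if its points have mutual distances at least
$\eta$. By \eqref{eq:ratio}, a ball of radius $t$ contains at most
\begin{equation}\label{eq:net}
(1+2t/\eta)^ne^{nt}
\end{equation}
points of such a set. We fix a maximal $\varepsilon$-separated set
$Z\subset\HH^n$.

We use three classical facts.
\begin{enumerate}
\item Each side of a triangle lies within distance $1$ of the union of the other
two sides.
\item A compact convex set at distance $t>0$ from a point lies in a half-space at
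distance $t$. By the formula for the angle of parallelism, it subtends an angle
at most $4\arctan e^{-t}\le4e^{-t}$ at that point.
\item (Crofton's formula \cite{Sa}.) There is an invariant measure $W$ on
hyperplanes such that the hyperplanes meeting a segment have measure equal to its
length. If $u$ is the position of the crossing point and $\varphi\in[0,\pi/2]$ is
the angle between the segment and the normal of the hyperplane, then
$(u,\varphi)$ has density $d\cos\varphi\,\sin^{d-1}\varphi$.
\end{enumerate}

\begin{lemma}\label{lem:farthest}
Let $F,F_1,\dots,F_k$ be nonempty compact convex sets and let $o\in\HH^n$.
Suppose that $\dist(F,F_i)\ge\Delta$ and $\dist(o,F_i)\le\dist(o,F)$ for all $i$.
Then every segment with endpoints in $F_1\cup\dots\cup F_k$ has distance at least
$\Delta/2-3$ from $F$.
\end{lemma}

\begin{proof}
Let $v_i$ be the point of $F_i$ nearest to $o$. A point $u\in[v_i,v_j]$ is within
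distance $1$ of $[o,v_i]$ or $[o,v_j]$, say the former. Then
$\dist(o,u)\le\dist(o,F)-\dist(u,v_i)+2$, and so
\[
\dist(u,F)\ge\dist(u,v_i)-2\ge\Delta-\dist(u,F)-2 .
\]
Hence $[v_i,v_j]$ has distance at least $\Delta/2-1$ from $F$. If $p\in F_i$ and
$p'\in F_j$, then $[p,p']$ lies within distance $2$ of
$[p,v_i]\cup[v_i,v_j]\cup[v_j,p']$, and the first and last of these segments lie
in $F_i$ and $F_j$.
\end{proof}

\subsection{Balls and Horoballs of Large Radius}

Let $r_0\le r\le\infty$, let $\fB$ be the space of balls of radius $r$, and put
$q=e^{-2r}$, so that $0\le q\le1/(100d)$. In a chart, the members of $\fB$ other
than horoballs centered at $\infty$ are
\begin{equation}\label{eq:ball}
B(a,h)=\{(x,y):|x-a|^2\le(h-y)(y-qh)\},\qquad a\in\EE^d,\ h>0 .
\end{equation}
We call the point $(a,h)$ the \emph{top} of $B(a,h)$. By \eqref{eq:dist} and
\eqref{eq:ball}, every point $p=(x,y)$ of $B(a,h)$ satisfies
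\begin{equation}\label{eq:top}
qh\le y\le h,\qquad|x-a|\le\sqrt{hy},\qquad\cosh\dist\big(p,(a,h)\big)\le h/y .
\end{equation}
We give $\fB$ the measure $\nu$ with density $2^dd\,(n\omega_n)^{-1}h^{-n}$ in
the coordinates $(a,h)$. It is isometry-invariant, and hence the same in all
charts. Indeed, for finite $r$ it is $2^dd\,(n\omega_n)^{-1}e^{-dr}$ times the
hyperbolic volume of the set of centers $(a,he^{-r})$. For $r=\infty$, an
isometry with boundary map $g$ takes $B(a,h)$ to $B(g(a),|g'(a)|h)$. Moreover,
\begin{equation}\label{eq:meet}
\nu\{B\in\fB:B\cap N_t(p)\ne\emptyset\}\le e^{dt}\qquad(p\in\HH^n,\ t\ge0).
\end{equation}
For finite $r$ this follows from $\sinh u\le e^u/2$, and for $r=\infty$ by
letting $q\downarrow0$. Thus a Poisson process on $\fB$ of intensity $K\nu$ is
locally finite, and it covers a given point at most $K$ times on average.

\begin{lemma}\label{lem:slab}
If $1\le y\le e^{1/m}$, $2\le h\le2e^{1/m}$ and
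$|x-a|\le\left(1-\frac1{8d}\right)\frac h2$, then $(x,y)\in B(a,h)$.
\end{lemma}

\begin{proof}
Put $t=2y/h$. Then $|t-1|\le e^{1/m}-1\le1.14/m$, so $(t-1)^2\le0.082/d$, and
\[
(h-y)(y-qh)=\frac{h^2}4(2-t)(t-2q)\ge\frac{h^2}4\big(1-(t-1)^2-4q\big)
\ge\frac{h^2}4\Big(1-\frac1{8d}\Big).\qedhere
\]
\end{proof}

For $z=(x,y)$ define
\begin{equation}\label{eq:Ez}
E_z=\Big\{B(a,h):\ e^{-1/(2m)}\le\frac h{2y}\le e^{1/(2m)},\quad
|a-x|\le\Big(1-\frac1{4d}\Big)\frac h2\Big\}.
\end{equation}

\begin{lemma}\label{lem:Ez}
Every ball in $E_z$ contains $N_\varepsilon(z)$ and has its top within distance
$2$ of $z$. Furthermore, $\nu(E_z)\ge1/50$.
\end{lemma}

\begin{proof}
After a translation and a dilation, $z=(0,e^{1/(2m)})$. The points $(x,y)$ of
$N_\varepsilon(z)$ have $1\le y\le e^{1/m}$ and
$|x|\le e^{1/8}\sinh\varepsilon\le1/(8d)$, so Lemma \ref{lem:slab} gives the
first claim. The second follows from \eqref{eq:top}, as $2e^{1/m}<3<\cosh2$.
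Finally, by \eqref{eq:omega},
\[
\nu(E_z)=\frac{d\,\omega_d}{n\omega_nm}\Big(1-\frac1{4d}\Big)^d
\ge\frac34\cdot\frac d{1.3\,m^2}\ge\frac1{50}.\qedhere
\]
\end{proof}

\section{Ball and Horoball Coverings of $\HH^n$}

We shall need to choose separated sets without breaking invariance.

\begin{lemma}\label{lem:choose}
Let $\eta>0$. To every open set $U\subset\HH^n$ one can assign a random
$\eta$-separated set $S\subset U$ with $U\subset N_\eta(S)$ almost surely, in
such a way that the law of $S$ depends equivariantly on $U$.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2,\dots$ be independent Poisson processes of unit intensity on
$\HH^n$. At step $k$, add to $S$ those points of $Y_k\cap U$ that have distance
at least $\eta$ from the other points of $Y_k$ and from all points added earlier.
Almost surely, every member of a countable base of open sets contains, for some
$k$, a point of $Y_k$ at distance at least $\eta$ from the rest of $Y_k$. So the
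open set $U\setminus N_\eta(S)$ is empty.
\end{proof}

\subsection{Small Radius Case}

For $r\le r_0$ the classical argument of \cite{Ro} is sufficient.

\begin{proposition}\label{prop:small}
For $0<r<\infty$ we have $\vartheta_n(r)=O(n\log n+nr)$.
\end{proposition}

\begin{proof}
Let $\eta=\min(r,1)/(2n)$ and $K=\log(V(r)/V(\eta))$. By \eqref{eq:ratio},
$K=O(n\log n+nr)$ and $V(r)\le4V(r-\eta)$. Center balls of radius $r$ at the
points of a Poisson process of intensity $K/V(r-\eta)$. Apply Lemma
\ref{lem:choose} to the uncovered set, with separation $2\eta\le r$, and add the
balls centered at $S$. The result is an invariant covering.

The balls of radius $\eta$ about the points of $S$ do not overlap, and their
points are farther than $r-\eta$ from the Poisson process. A given point has the
latter property with probability $e^{-K}$. Hence $S$ has intensity at most
$e^{-K}/V(\eta)=1/V(r)$, and the density of the covering is at most $4K+1$.
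\end{proof}

\subsection{Large Radius Case}

In this subsection $r_0\le r\le\infty$. For a compact convex set $F$ we write
$F^+=N_3(F)$, which is again compact and convex. A \emph{system of islands} is a
family $(F_i)$ of nonempty compact convex sets with $\dist(F_i^+,F_j^+)\ge D$ for
$i\ne j$. Such a family is locally finite.

\subsubsection{Enclosing the Holes in Islands}

We define \emph{linked} finite subsets of $\HH^n$ recursively. A single point is
linked. If $T_1$ and $T_2$ are disjoint linked sets with
$\dist(\conv T_1,\conv T_2)\le4D$, then $T_1\cup T_2$ is linked. This merging rule
is modeled on bootstrap percolation \cite{AL}.

The union of two intersecting linked sets $T'$ and $T$ is linked. To see this, use
induction on $|T|$. If $|T|>1$, write $T=T_1\cup T_2$ as above, with $T_1$ meeting
$T'$. Then $T'\cup T_1$ is linked. We may add $T_2$ by induction if it meets
$T'\cup T_1$, and by the definition if it does not.

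Convex hulls in $\HH^n$ have volume at most linear in the number of points
\cite{BE}. We need a statement of this kind with a constant independent of $n$.

\begin{lemma}\label{lem:walk}
Let $T$ be a $D$-separated linked set of $k$ points. Then there is a sequence of
$64k$ points, starting at any prescribed point of $T$ and containing all of $T$,
in which consecutive points have distance at most $2D$.
\end{lemma}

\begin{proof}
A hyperplane that meets $\conv(T_1\cup T_2)$ meets $\conv T_1$, $\conv T_2$, or a
shortest segment between them, since the union of these three sets is connected.
By induction, the hyperplanes meeting $\conv T$ have $W$-measure at most
$4D(k-1)$.

Extend $T$ to a maximal $D$-separated subset $P=\{p_0,\dots,p_l\}$ of $\conv T$,
numbered by increasing distance from $p_0$. For $i\ge1$ let $J_i$ be the initial
segment of $[p_i,p_0]$ of length $D/4$. Let $\cH_i$ be the set of hyperplanes
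crossing the interior of $J_i$ with $\varphi\le\pi/2-1/\sqrt d$. By Crofton's
formula,
\[
W(\cH_i)=\frac D4\cos^d\big(1/\sqrt d\,\big)\ge\frac D8 .
\]
For $j<i$, Lemma \ref{lem:farthest} with $o=p_0$ shows that $[p_0,p_j]$ has
distance at least $D/2-3$ from $p_i$. So at any point of $J_i$ it subtends an
angle at most $4e^{3-D/4}<1/\sqrt d$. It follows that every hyperplane in $\cH_i$
strictly separates $p_i$ from $\{p_0,\dots,p_{i-1}\}$. The sets $\cH_i$ are
therefore disjoint, and their members meet $\conv T$. Hence $lD/8\le4D(k-1)$,
and $|P|\le32k$.

The balls of radius $D$ about $P$ cover the connected set $\conv T$, so $P$ has a
spanning tree with edges of length at most $2D$. Traverse each edge twice, and
repeat the last point as often as needed.
\end{proof}

\begin{proposition}\label{prop:holes}
There is a number $K=O(n\log n)$ with the following property. If $\cB_1$ is a
Poisson process on $\fB$ of intensity $K\nu$, then the set $U$ left uncovered by
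$\cB_1$ is contained in the union of a random system of islands. The islands can
be given charts so that the joint law of $\cB_1$, the islands and their charts is
invariant.
\end{proposition}

\begin{proof}
By \eqref{eq:net}, a ball of radius $3D$ contains at most
$M=(1+60nD)^ne^{3nD}$ points of $Z$. Put $K=50\big(64\log(2M)+1\big)$, which is
$O(n\log n)$. Let $S\subset U$ be given by Lemma \ref{lem:choose} with $\eta=D$.

Fix a chart and a point $o$. Suppose that $S$ has a linked subset $T$ of size $k$
that meets $N_1(o)$. Move every point of $T$ to a nearest point of $Z$, and call
the resulting set $T'$. Rounding the sequence of Lemma \ref{lem:walk} in the same
way, we see that $T'$ is contained in a sequence of $64k$ points of $Z$ that
starts in $N_{3D}(o)$ and has steps of length at most $3D$. There are thus at
most $(2M)^{64k}$ possibilities for $T'$.

The $k$ points of $T'$ have mutual distances greater than $4$, so by Lemma
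\ref{lem:Ez} the sets $E_z$, $z\in T'$, are disjoint. None of them contains a ball
of $\cB_1$, because $N_\varepsilon(z)$ meets $U$. For a given $T'$ this has
probability at most $e^{-Kk/50}$. Therefore a set $T$ as above exists with
probability at most $(2M)^{64k}e^{-Kk/50}=e^{-k}$.

Apply the Borel--Cantelli lemma for each $o\in Z$. Almost surely, the linked
subsets of $S$ through any one point have bounded size. Since unions of
intersecting linked sets are linked, the maximal linked subsets $T_i$ partition
$S$. By maximality their convex hulls are more than $4D$ apart. The sets
$F_i=N_D(\conv T_i)$ cover $U$, and $\dist(F_i^+,F_j^+)\ge2D-6\ge D$.

Finally, independently for each $i$, choose a uniformly random point of $T_i$ and
a uniformly random orthonormal frame there. Give $F_i$ the chart that takes this
frame to the standard frame at $(0,1)$. Every step is equivariant.
\end{proof}

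\subsubsection{Covering One Island}

Put $\lambda=3000\,n\log n$, and let $\bP$ be the law of the Poisson process on
$\fB$ of intensity $\lambda\nu$. We reweight $\bP$ so that a given island is
certainly covered, while the law of the balls in each of certain small subsets of
$\fB$ is unchanged. The value of $\lambda$ does not depend on the size of the
island.

\begin{proposition}\label{prop:one}
To every nonempty compact convex set $F$ with a chart one can assign,
equivariantly, finitely many disjoint subsets of $\fB$ called cells, a grouping
of the cells into layers, and a bounded function $w(\cB)\ge0$ that depends only
on the balls of $\cB$ in the cells, such that the following hold.
\begin{enumerate}
\item[(a)] If $w(\cB)>0$, then $\cB$ covers $F$.
\item[(b)] If the contents of at most one cell of each layer are fixed
arbitrarily, then the $\bP$-average of $w$ over the contents of the other cells
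is $1$.
\item[(c)] Every ball in a cell meets $F^+$.
\item[(d)] If $B$ and $B'$ lie in different cells of the same layer, then every
segment from a point of $B$ to a point of $B'$ comes within distance $10r_0$ of
$F^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
All choices are made in the coordinates of the chart, which ensures equivariance.
We describe the layer that covers the part of $F$ in the slab
$\Sigma=\{1\le y\le e^{1/m}\}$.

\emph{The cells.} Tile $\EE^d$ by a grid of half-open cubes $Q$ of side
$s=1/(\lambda\sqrt d)$. Let $Q'$ be the cube concentric with $Q$ of side
$(1-\frac1{2d})s$; its volume is at least $s^d/2$. Put $h_j=2e^{j/m^2}$ and
\[
X_{Q,j}=\{B(a,h):a\in Q',\ h_j\le h<h_{j+1}\},\qquad
X_Q=\bigcup_{j=0}^{m-1}X_{Q,j}.
\]
Using $1-e^{-d/m^2}\ge1/26$ and $n\omega_n\ge\omega_d\ge d^{-d/2}$, we obtain
\begin{equation}\label{eq:cell}
\nu(X_{Q,j})\ge\frac{(2s/h_j)^d}{52\,n\omega_n},\qquad
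\nu(X_Q)\le\frac{s^d}{n\omega_n}\le\frac1\lambda .
\end{equation}
Let $\cQ$ be the finite set of cubes $Q$ for which some ball of $X_Q$ meets
$F\cap\Sigma$. The cells of the layer are the sets $X_Q$ with $Q\in\cQ$.

Define the \emph{type} $\tau_Q(\cB)$ to be $j$ if $\cB$ has exactly one ball in
$X_Q$ and this ball lies in $X_{Q,j}$. In all other cases the type is $*$. Let
$p_{Q,\tau}>0$ be the $\bP$-probability of type $\tau$. By \eqref{eq:cell},
\begin{equation}\label{eq:p}
p_{Q,j}=\lambda\nu(X_{Q,j})e^{-\lambda\nu(X_Q)}\ge1000\,n\log n\cdot\nu(X_{Q,j}).
\end{equation}

\emph{A random pattern of types.} Choose $J$ uniformly from $\{0,\dots,m-1\}$, and
put $\rho_j=(1-\frac1{4d})h_j/2$. By Theorem \ref{thm:rogers}, or trivially if
$d\le2$, there is a periodic covering of $\EE^d$ by balls of radius $\rho_J$ with
density at most $10n\log n$. Let $Y$ be a uniformly random translate of its set
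of centers. Call $Q$ \emph{selected} if it meets $Y$, and let $\pi_{Q,j}$ be the
probability that $J=j$ and $Q$ is selected. By \eqref{eq:cell}, \eqref{eq:omega}
and \eqref{eq:p},
\[
\pi_{Q,j}\le\frac{10n\log n\cdot s^d}{m\,\omega_d\,\rho_j^d}
\le10n\log n\cdot\frac43\cdot52\cdot1.3\cdot\nu(X_{Q,j})\le p_{Q,j}.
\]
Put $\pi_{Q,*}=0$. If $Q$ is selected, set $\sigma_Q=J$. Otherwise draw
$\sigma_Q$ at random, giving each type $\tau$ a probability proportional to
$p_{Q,\tau}-\pi_{Q,\tau}$. Then $\Pr(\sigma_Q=\tau)=p_{Q,\tau}$ for all $Q$ and
$\tau$. The weight of the layer is
\begin{equation}\label{eq:weight}
w_\Sigma(\cB)=\frac{\Pr\big(\sigma_Q=\tau_Q(\cB)\text{ for all }Q\in\cQ\big)}
{\prod_{Q\in\cQ}p_{Q,\tau_Q(\cB)}} .
\end{equation}

The dilations by $e^{k/m}$, $k\in\mathbb{Z}$, are isometries. We use them to carry
out the same construction for each of the finitely many slabs $e^{k/m}\Sigma$ that
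meet $F$. Cells of different layers are disjoint, since their tops have different
heights. Let $w$ be the product of the weights of the layers. It suffices to check
(a)--(d) for the layer of $\Sigma$.

(a) If $w_\Sigma(\cB)>0$, then the types of $\cB$ on $\cQ$ agree with $\sigma$ for
some outcome of $J$, $Y$ and $\sigma$. Let $(x,y)\in F\cap\Sigma$. Some point of
$Y$ is within distance $\rho_J$ of $x$; let $Q$ be its cube. As $Q$ has diameter
$1/\lambda\le1/(8d)$, Lemma \ref{lem:slab} shows that every ball of $X_{Q,J}$
contains $(x,y)$. Hence $Q\in\cQ$ and $\tau_Q(\cB)=J$, so $\cB$ contains such a
ball.

(b) Under $\bP$ the types of different cells are independent. If only the cell
$X_Q$ is fixed, and has type $\tau$, then the average of \eqref{eq:weight} is
$\Pr(\sigma_Q=\tau)/p_{Q,\tau}=1$. If no cell is fixed it is also $1$.

(c) Each cell contains a ball meeting $F\cap\Sigma$, and by \eqref{eq:top} the
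top of this ball is within distance $2$ of $F$. Any two tops in one cell are at
distance at most $1/m+1/\lambda<1$. So all tops lie in $F^+$.

(d) Let $p=(x,y)\in B(a,h)$ and $p'=(x',y')\in B(a',h')$, where the two balls lie
in different cells. Then $2\le h,h'\le3$ and $|a-a'|\ge g$, where $g=s/(2d)$. If
$y\ge g^2/48$, then $\cosh\dist(p,(a,h))\le144/g^2$ by \eqref{eq:top}, and
similarly for $p'$.

Suppose that both heights are below $g^2/48$. Then \eqref{eq:top} gives
$|x-a|,|x'-a'|\le g/4$, so $|x-x'|\ge g/2$. The segment $[p,p']$ is an arc of a
semicircle whose diameter contains $x$ and $x'$. After a horizontal displacement
of $g/4$ from $p$ its height is therefore at least
$\sqrt{(g/4)(|x-x'|-g/4)}\ge g/4$. So it contains a point $v$ of height $g/4$ at
horizontal distance at most $g/2$ from $a$. By \eqref{eq:dist},
$\cosh\dist(v,(a,h))\le10/g\le144/g^2$.

In all cases the distance from $[p,p']$ to one of the two tops is at most
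$\log(288/g^2)=\log(1152\lambda^2d^3)\le10\log(10n)$, and the tops lie in $F^+$.
\end{proof}

\subsubsection{Covering All Islands}

The cells of different islands may overlap, however far apart the islands are.
Nevertheless their weights can be multiplied.

\begin{proposition}\label{prop:all}
For every system of islands $(F_i)$ with charts there is a random locally finite
family $\cB_2\subset\fB$ that almost surely covers all the islands, and that covers
each point of $\HH^n$ at most $\lambda$ times on average. Its law depends
measurably and equivariantly on the islands and their charts.
\end{proposition}

\begin{proof}
Let $w_i$ be the weight of $F_i$. For a finite set $I$ of indices define the
measure
\[
\bP_I=\Big(\prod_{i\in I}w_i\Big)\bP .
\]
Fix $o\in\HH^n$, and for $t\ge0$ let $\fB_t$ be the set of balls meeting
$N_t(o)$. It has finite measure by \eqref{eq:meet}.

\emph{Claim.} Suppose that $i\in I$ maximizes $\dist(o,F_i^+)$ over $I$, and that
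this distance is at least $t+D/2$. Then $\bP_I$ and $\bP_{I\setminus\{i\}}$ have
the same marginal on $\cB\cap\fB_t$.

Call a cell of $F_i$ \emph{exposed} if it contains a ball that meets $N_t(o)$ or
one of the sets $F_j^+$, $j\in I\setminus\{i\}$. Apply Lemma \ref{lem:farthest} to
these convex sets, with $F=F_i^+$ and $\Delta=D/2$. Every segment with endpoints
in their union has distance at least $D/4-3>10r_0$ from $F_i^+$. By (d), each
layer of $F_i$ has at most one exposed cell. The cells that are not exposed are
disjoint from $\fB_t$, and by (c) they are disjoint from all cells of the islands
$F_j$, $j\in I\setminus\{i\}$.

Now integrate a bounded function of $\cB\cap\fB_t$ against $\bP_I$. A Poisson
process has independent restrictions to disjoint sets, so we may integrate first
over the contents of the unexposed cells of $F_i$. Only the factor $w_i$ depends on
them, and by (b) it integrates to $1$. This proves the Claim.

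Take $t=0$ first. If $|I|\ge2$, the farthest set $F_i^+$ has distance at least
$D/2$ from $o$, so we can remove indices until a single index $i$ remains. By (b),
$\bP_{\{i\}}$ is a probability measure under which the contents of each cell, and
of the complement of all cells, have the same law as under $\bP$. Its intensity is
thus $\lambda\nu$. Consequently every $\bP_I$ is a probability measure, and by
\eqref{eq:meet}
\begin{equation}\label{eq:mean}
\int\#\{B\in\cB:o\in B\}\,d\bP_I(\cB)=\lambda\nu(\fB_0)\le\lambda .
\end{equation}

For general $t$, let $I_t$ be the finite set of indices with
$\dist(o,F_i^+)<t+D/2$. By the Claim, the law of $\cB\cap\fB_t$ under $\bP_I$ is
the same for all finite $I\supset I_t$. These laws are consistent as $t$ grows, so
by Kolmogorov's extension theorem they define a random locally finite family
$\cB_2$. Its law has the following characterization: the balls meeting any given
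compact set are distributed as under $\bP_I$, for all sufficiently large finite
$I$. This does not refer to $o$, and it shows that the law is a measurable and
equivariant function of the data.

The bound \eqref{eq:mean} holds for every $o$ and passes to $\cB_2$. Finally,
$w_i>0$ holds $\bP_I$-almost surely whenever $i\in I$, and by (c) this event
depends only on the balls meeting $F_i^+$. So $w_i(\cB_2)>0$ almost surely, and
$\cB_2$ covers $F_i$ by (a).
\end{proof}

\begin{corollary}\label{cor:large}
For $r_0\le r\le\infty$ we have $\vartheta_n(r)=O(n\log n)$.
\end{corollary}

\begin{proof}
Sample $\cB_1$, the islands and their charts as in Proposition \ref{prop:holes}.
Given these, sample $\cB_2$ as in Proposition \ref{prop:all}. Then
$\cB_1\cup\cB_2$ is an invariant covering of density at most $K+\lambda$.
\end{proof}

\subsection{Coverings of Bounded Multiplicity}

We now give up invariance and bound the multiplicity at every point. As in the
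proof of the Erd\H{o}s--Rogers theorem by F\"uredi and Kang \cite{FK}, we use the
Lov\'asz local lemma \cite{AS}. It states that finitely many events can be avoided
simultaneously if each has probability at most $1/(e(M+1))$ and is mutually
independent of all but at most $M$ of the others.

\begin{lemma}\label{lem:LLL}
In a measure space, let $G_z\subset H_z$ be sets such that $G_z$ has measure at
least $1/100$, $H_z$ has measure at most $3$, and each $H_z$ meets at most $M$ of
the others. Given finitely many of the sets $G_z$, there is a finite subset of
their union that meets each of them and has at most $600\log(2e(M+1))$ points in
every $H_z$.
\end{lemma}

\begin{proof}
Take a Poisson process on the union, with intensity $L=100\log(2e(M+1))$ times the
measure. Call $z$ bad if $H_z$ receives more than $6L$ points, or if $G_z$ is one
of the given sets and receives none. Only finitely many $z$ can be bad. Each is bad
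with probability at most $(e/4)^{3L}+e^{-L/100}\le1/(e(M+1))$, and this event
depends only on the points in $H_z$. So the local lemma applies.
\end{proof}

\begin{proposition}\label{prop:mult}
For $0<r\le\infty$ there is a locally finite covering of $\HH^n$ by balls of radius
$r$ in which every point is interior to at most $O(n\log n)$ balls.
\end{proposition}

\begin{proof}
Fix a chart and put $o=(0,1)$. For each $t$ we first cover $N_t(o)$ by a finite
family whose multiplicity is $O(n\log n)$ everywhere. In both cases below, Lemma
\ref{lem:LLL} is applied with the given sets $G_z$, $z\in Z'\cap N_{t+1}(o)$, where
$Z'$ is the index set.

\emph{Small radius.} Let $r<r_0$ and $\eta=\min(r,1)/(2n)$, and let $Z'$ be a
maximal $\eta$-separated set. Take $G_z=N_{r-\eta}(z)$ and $H_z=N_{r+\eta}(z)$, with
the volume divided by $V(r)$ as the measure. By \eqref{eq:ratio} and \eqref{eq:net},
Lemma \ref{lem:LLL} applies with $\log M=O(n\log n)$. It gives the centers of the
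required family.

\emph{Large radius.} Let $r\ge r_0$, $Z'=Z$ and $A=10^5$. For $z=(x,y)\in Z$, let
$H_z$ be the set of balls $B(a,h)$ that meet $N_\varepsilon(z)$ and have
$h\le2Ay$. Let $G_z$ be $E_z$ with the balls that contain $o$ and have $h>A$
removed. For each $h>A$, the values of $a$ in \eqref{eq:Ez} fill a Euclidean ball
of radius at least $3h/8$, while those removed satisfy $|a|\le\sqrt h$. Hence
$\nu(G_z)\ge\nu(E_z)/2\ge1/100$. Also $\nu(H_z)\le3$ by \eqref{eq:meet}. By
\eqref{eq:top}, the tops of the balls in $H_z$ are within distance $O(1)$ of $z$, so
\eqref{eq:net} gives $\log M=O(n\log n)$. We obtain a finite family $\cF$ and a
number $k=O(n\log n)$ such that
\begin{enumerate}
\item[(i)] each point of $N_t(o)$ lies in a ball of $\cF$ whose top is within
distance $3$ of it;
\item[(ii)] each point $(x,y)$ of $\HH^n$ lies in at most $k$ balls $B(a,h)\in\cF$
with $h\le Ay$.
\end{enumerate}
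Go through $\cF$ in order of decreasing $h$, and discard a ball if the
$3$-neighborhood of its top is contained in a ball already kept. By (i), the kept
balls cover $N_t(o)$.

Consider the kept balls that contain a given point $(x,y)$ and have tops higher
than $Ay$. Let $B(a,h)$ be one with the lowest top, and let $B(a',h')$ be any of
them. We claim that $h'\le Ah/2$. Suppose not. A point $(x'',y'')$ within distance
$3$ of $(a,h)$ has $|x''-a|\le11h$ and $h/21\le y''\le21h$. By \eqref{eq:top} we
have $qh'\le y<h/A$ and
\[
|x''-a'|\le11h+2\sqrt{h'y}\le18\sqrt{hh'/A},\qquad
(h'-y'')(y''-qh')\ge\frac{h'}2\cdot\frac h{42}.
\]
Since $18^2\cdot84<A$, the point lies in $B(a',h')$. So $B(a,h)$ would have been
discarded, which proves the claim.

The function $u\mapsto(h'-u)(u-qh')$ increases for $u\le h'/2$, and
$y\le h/2\le h'/2$. Hence all the balls under consideration contain $(x,h/2)$. By
the claim and (ii) there are at most $k$ of them. The kept family therefore has
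multiplicity at most $2k$.

\emph{Passage to the limit.} By the multiplicity bound and a comparison of volumes,
the number of balls meeting a given compact set is bounded independently of $t$.
These balls range over a compact subset of the space of balls. For horoballs this
is so because none of them contains $N_{1+\log A}(o)$, by the choice of $G_z$. As
$t\to\infty$, a diagonal subsequence of our families converges to a locally finite
covering of $\HH^n$. A point interior to $l$ balls of the limit lies in $l$ balls of
an approximating family, so $l=O(n\log n)$.
\end{proof}

\section{Discussion}

Proposition \ref{prop:small}, Corollary \ref{cor:large} and Proposition
\ref{prop:mult} together give our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every $n\ge2$
and every $0<r\le\infty$.
\begin{enumerate}
\item[(1)] $\HH^n$ has an invariant covering by balls of radius $r$ with density at
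most $Cn\log n$.
\item[(2)] $\HH^n$ has a covering by balls of radius $r$ in which no point is
interior to more than $Cn\log n$ balls.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) cannot be obtained by averaging a covering from part (2), as it could be
in $\EE^n$. The isometry group of $\HH^n$ is not amenable, and the orbit closure of
an arrangement need not carry an invariant probability measure.
\end{remark}

Together with \cite{Ro}, \cite{ER} and \cite{BW}, the theorem gives the bound
$O(n\log n)$ for balls of every radius in all three spaces of constant curvature. As
a bound uniform in $r$ it is sharp up to the logarithm, and any improvement of its
order would improve the order in Rogers' Euclidean theorem for balls.

\begin{corollary}
The optimal covering densities of $\HH^n$ satisfy
\[
(e^{-3/2}+o(1))\,n\le\vartheta(\EE^n)\le\sup_{0<r\le\infty}\vartheta_n(r)\le Cn\log n .
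\]
\end{corollary}

\begin{proof}
The first inequality is \cite{CFR}, so only the middle one needs proof. Fix $L>0$.
An invariant covering of density $\delta$ has an outcome with at most
$\delta V((L+1)r)/V(r)$ centers in $N_{(L+1)r}(o)$, and these balls cover
$N_{Lr}(o)$. The inverse of the exponential map at $o$ does not increase distances,
so the same number of unit balls covers a Euclidean ball of radius $L$. The least
such number is $(\vartheta(\EE^n)+o(1))L^n$ as $L\to\infty$. Let $r\to0$ and then
$L\to\infty$.
\end{proof}

Our constant $C$ is large, and the theorem does not compete with the explicit
coverings known in low dimensions. The two parts of the theorem are realized by
different coverings, and we do not know whether an invariant covering can have
multiplicity $O(n\log n)$ for every radius. Nor do we know whether density
$O(n\log n)$ is attained for every radius by periodic coverings.

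\end{document}
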